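# Global regularity and instantaneous loss of vacuum for the quantum Navier–Stokes equations with finite-energy data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the compressible Navier–Stokes–Korteweg system with viscosity $\rho$ and capillarity $1/\rho$ on $\mathbb R^2$ and $\mathbb R^3$, with positive far-field density. We prove that every initial datum of finite energy generates a global solution that is smooth and has positive density for all $t>0$. The initial density may be unbounded and may vanish on open sets. For $t\ge\tau>0$, all bounds are uniform in time and depend on the datum only through its energy. In three dimensions the pressure may be $\rho^\gamma$ with $1\le\gamma\le3$, or the energy-supercritical law $\rho^3\log^2(e+\rho)$.

## 1. Introduction

Let $d\in\{2,3\}$. On $\mathbb R^d$ we consider

$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho u)=0,\\
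&(\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla P(\rho)=2\operatorname{div}(\rho\,\mathbb Du)+\kappa\operatorname{div}(\rho\nabla^2\log\rho),
\end{aligned}\tag{1.1}
$$

where $\mathbb Du$ is the symmetric gradient and $(\rho,u)\to(\bar\rho,0)$ at infinity, with $\bar\rho>0$. Replacing $\rho$ by $\rho/\bar\rho$ and $P$ by $P(\bar\rho\,\cdot)/\bar\rho$, we take $\bar\rho=1$. **Unless stated otherwise, $\kappa=1$.**

### 1.1 Previous results

For $P=\rho^\gamma$, Huang, Gu and Lei [7] proved global existence of strong solutions for arbitrarily large data satisfying

$$
\inf\rho_0>0,\qquad \rho_0-1\in H^3,\qquad u_0\in H^2. \tag{1.2}
$$

Their range is $\gamma\ge1$ for $d=2$ and $1\le\gamma<8/3$ for $d=3$, and their density bounds depend on the time interval. The three-dimensional results for data of this type are as follows.

| Authors | Setting | Range |
|---|---|---|
| Huang–Meng–Zhang [10] | torus | $\gamma<7/3$ |
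| Huang–Gu–Lei [7] | $\mathbb R^3$ | $\gamma<8/3$ |
| Huang–Meng [9] | torus | $\gamma<11/4$ |
| Li–Lü–Zhou [15] | bounded convex domains | $\gamma<3$ |
| Huang–Zhou [11] | torus and $\mathbb R^3$, with Poisson coupling | $\gamma\le3$ |

The density bounds in [11] are uniform in time. They depend on $\inf\rho_0$ and on the norms in (1.2), and on $\mathbb R^3$ their proof uses the dissipation supplied by the electric field.

Vacuum at spatial infinity is treated in [5], for $\rho_0>0$ with $\nabla\log\rho_0\in L^\infty$; see also [12] for the Poisson-coupled system. The papers [6, 8] allow unequal viscosity and capillarity coefficients, for the different viscosity law $\rho^\alpha$ with $\alpha<1$. For data of merely finite energy, global weak solutions are known [1, 2, 13, 14]. To my knowledge, no large-data regularity theorem for (1.1) covers such data or allows $\rho_0$ to vanish at a point.

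The exponent $3$ is a scaling barrier. The scaling $(\rho,u)\mapsto(L^{2/(\gamma-1)}\rho,Lu)(Lx,L^2t)$ multiplies the energy by $L^{2/(\gamma-1)+2-d}$, so $\gamma=3$ is energy-critical when $d=3$.

### 1.2 Main results

Put $h(\rho)=(e+\rho)^{\gamma-1}\log^\beta(e+\rho)$, where

$$\gamma\ge1,\qquad 0\le\beta\le2,\qquad\text{and }\gamma\le3\text{ if }d=3.$$

We assume that $P\in C[0,\infty)\cap C^\infty(0,\infty)$ and that, for some $K\ge1$,

$$
P(0)=0,\qquad 0<P'\le Kh\ \text{ on }(0,\infty),\qquad P'\ge h/K\ \text{ on }[\tfrac12,\infty).\tag{P}
$$

Examples are $\rho^\gamma$ and $\rho^3\log^2(e+\rho)$. The energy is

$$
\mathcal E=\int\Big(\tfrac12\rho|u|^2+2|\nabla\sqrt\rho|^2+\Pi(\rho)\Big)dx,\qquad \Pi(\rho)=\int_1^\rho(\rho-s)\frac{P'(s)}s\,ds .
$$

Let $X^k=C([0,T];H^k)\cap L^2(0,T;H^{k+1})$. A *strong solution* on $[0,T]$ has $\inf\rho>0$, $\rho-1\in X^3$ and $u\in X^2$. The equations then give $\rho_t\in X^1$ and $u_t\in X^0$, so this is the class used in [7]. For $M\ge1$ let

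$$\mathcal B_M=\{(\rho,u):\ \rho\ge1/M,\ \ \|\rho-1\|_{H^3}+\|\rho u+\nabla\rho\|_{H^2}\le M\}.$$

The union of these sets is the class (1.2).

**Theorem 1.** *Assume (P). Let $\rho_0\ge0$ and $u_0$ satisfy $\sqrt{\rho_0}-1\in H^1$ and have energy $\mathcal E_0\le E<\infty$. Then (1.1) has a solution $(\rho,u)\in C^\infty(\mathbb R^d\times(0,\infty))$ with the following properties.*

*(a) For every $\tau>0$ and $k\ge0$ there is $C=C(d,P,E,\tau,k)$ such that*
$$C^{-1}\le\rho(x,t)\le C,\qquad \|\rho(t)-1\|_{H^k}+\|u(t)\|_{H^k}\le C\qquad(x\in\mathbb R^d,\ t\ge\tau).$$

*(b) As $t\downarrow0$, $(\sqrt\rho-1,\sqrt\rho\,u)\to(\sqrt{\rho_0}-1,\sqrt{\rho_0}\,u_0)$ strongly in $H^1\times L^2$. For all $t>0$,*
$$\mathcal E(t)+2\int_0^t\!\!\int\rho|\mathbb Du|^2=\mathcal E_0 .$$

*(c) $\|\rho(t)-1\|_\infty+\|u(t)\|_\infty\to0$ as $t\to\infty$.*

*(d) If $(\rho_0,u_0)\in\mathcal B_M$, the solution is the unique global strong solution. It stays in $\mathcal B_{M'}$ for all $t\ge0$, where $M'=M'(d,P,M)$.*

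Theorem 1 contains the theorem of [7]. It goes beyond the results of §1.1 in three ways.

1. Hypothesis (1.2) is replaced by finiteness of the energy. Any initial vacuum disappears instantly.
2. The bounds in (a) hold up to $t=\infty$ and depend on the datum only through its energy.
3. In three dimensions the pressure may exceed the critical cubic growth by a factor $\log^2\rho$. This is new even for the data (1.2).

The uniformity of these bounds also gives large global solutions on both sides of $\kappa=1$, and for power laws with $\gamma>3$.

**Theorem 2.** *Let $M\ge1$. In each of the following cases, every datum in $\mathcal B_M$ generates a unique global strong solution of (1.1), which stays in some $\mathcal B_{M'}$ for all time.*

*(i) $P$ satisfies (P) and $|\kappa-1|\le\eta$, for a suitable $\eta=\eta(d,P,M)>0$.*

*(ii) $d=3$, $\kappa=1$ and $P=\rho^\gamma$ with $3<\gamma\le\gamma_M$, for a suitable $\gamma_M>3$.*

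The margins in Theorem 2 depend on $M$. We do not prove regularity for all data at a fixed $\gamma>3$ or a fixed $\kappa\ne1$. We also do not prove uniqueness for data of merely finite energy.

### 1.3 Method

As in all the works above, we use the effective velocity $v=u+\nabla\log\rho$, which goes back to Bresch, Desjardins and Lin [3] and Jüngel [13]. Earlier proofs propagate high moments of $v$, or its supremum, from the initial time. For finite-energy data these quantities are initially infinite, so we must show that the flow creates them.

Where the density is not small, viscosity does this. Near vacuum we use instead that fast fluid leaves the low-density region quickly. We measure this with a multiplier like the one in the kinetic moment lemma of Lions and Perthame [16]. Its centre is averaged over the low-density region, in the spirit of the interaction Morawetz estimate [4].

Two further ideas are borrowed. The pairing of a fourth velocity moment with a density moment comes from Huang and Zhou [11]. The use of very high velocity moments to exclude vacuum comes from Huang, Meng and Zhang [10].

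## 2. Reformulation and local theory

Write $\psi=\sqrt\rho$, $v=u+\nabla\log\rho$, $m=\rho v$ and $U=(\rho-1,m)$. We have the identities

$$\Delta(\rho u)+\nabla\operatorname{div}(\rho u)=\operatorname{div}(2\rho\,\mathbb Du+u\otimes\nabla\rho+\nabla\rho\otimes u),\qquad \rho\nabla^2\log\rho=\nabla^2\rho-\frac{\nabla\rho\otimes\nabla\rho}\rho .$$

They show that, for positive $\rho$, system (1.1) is equivalent to

$$
\begin{aligned}
\rho_t-\Delta\rho&=-\operatorname{div}m,\\
m_t-\Delta m&=-\operatorname{div}\Big(\frac{m\otimes m}\rho+(P(\rho)-P(1))I\Big)+(\kappa-1)\operatorname{div}(\rho\nabla^2\log\rho).
\end{aligned}\tag{2.1}
$$

For $\kappa=1$ the second equation can also be written as

$$\rho(v_t+u\cdot\nabla v)+\nabla P=\operatorname{div}(\rho\nabla v).\tag{2.2}$$

We use the standard heat estimate, valid for $T\le1$:

$$\|f\|_{X^k}\le C_0\big(\|f(0)\|_{H^k}+\|f_t-\Delta f\|_{L^2_tH^{k-1}}\big).\tag{2.3}$$

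**Lemma 2.1.** *Let $P$ be smooth on $(0,\infty)$ and $M\ge1$. There are $T_M\in(0,1]$ and $\eta_M>0$ such that, for data in $\mathcal B_M$ and $|\kappa-1|\le\eta_M$, there is a strong solution on $[0,T_M]$ with $\rho\ge1/(2M)$. The map $(U_0,\kappa)\mapsto U\in X^3\times X^2$ is bounded and Lipschitz. Any strong solution with the same datum agrees with this one near $t=0$.*

*The constants depend on $P$ only through bounds for finitely many derivatives on a compact subinterval of $(0,\infty)$ determined by $M$.*

*Proof.* Take $m$ in the ball of radius $2C_0M$ in $X^2$, and solve the first equation of (2.1). By (2.3), $\rho-1\in X^3$ is a bounded Lipschitz function of $(\rho_0,m)$. Also

$$\|\rho(t)-\rho_0\|_{H^2}\le\sqrt T\,\|\rho_t\|_{L^2_tH^2}\le C_M\sqrt T,$$

so $\rho\ge1/(2M)$ if $T$ is small.

Since $H^2$ is an algebra, the first flux in the second equation is a bounded Lipschitz function of $(\rho_0,m)$ with values in $L^\infty_tH^2$. The same holds for $\rho\nabla^2\log\rho$ with values in $L^2_tH^2$. By (2.3), the Duhamel term in the second equation has size and Lipschitz constant at most $C_M(\sqrt T+|\kappa-1|)$ in $X^2$.

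The contraction principle gives existence and Lipschitz dependence. Any other strong solution lies in the same ball on a short enough interval, which gives local uniqueness. ∎

**Lemma 2.2.** *Let $\kappa=1$ and $0<\tau\le1$. If a strong solution satisfies $L^{-1}\le\rho\le L$ and $|m|\le L$ on $[t-\tau,t]$, then for every $k$*
$$\|U(t)\|_{H^k}\le C(d,P,k,L,\tau)\sup_{[t-\tau,t]}\|U\|_2 .$$

*Proof.* System (2.1) reads $U_t-\Delta U=-\operatorname{div}F(U)$, where $F$ is smooth on $\{\rho>0\}$ and $F(0)=0$. Moser's composition estimate gives $\|F(U)\|_{H^k}\le C\|U\|_{H^k}$. Let $\zeta$ be a time cutoff vanishing near $t-\tau$. Then (2.3) gives

$$\|\zeta U\|_{X^k}\le C\|U\|_{L^2(\operatorname{supp}\zeta;H^k)}.$$

The left side controls $\zeta U$ in $L^2_tH^{k+1}$. Induct on $k\ge0$ with nested cutoffs. ∎

Call a solution *regular* on a compact time interval $I$ if $\inf\rho>0$ and $U\in C^\infty(I;H^k)$ for all $k$. By Lemma 2.2 and the equations, strong solutions with $\kappa=1$ are regular away from the initial time.

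## 3. An a priori estimate depending only on the energy

**Proposition 3.1.** *Assume (P) and $\kappa=1$. Let $0<\tau\le1$ and $T=6\tau$. Every regular solution on $[0,T]$ with $\mathcal E(0)\le E$ satisfies*
$$C^{-1}\le\rho(\cdot,T)\le C,\qquad |m(\cdot,T)|\le C,$$
*where $C$ depends only on $d,\gamma,\beta,K,E,\tau$.*

This section proves the proposition. The letters $c,C$ denote positive constants with this dependence. The function $h$ is nondecreasing, with $h\ge1$ and $h(2\rho)\le Ch(\rho)$. By (P),

$$0\le P(\rho)\le K\rho\,h(\rho).\tag{3.1}$$

### 3.1 Consequences of the energy identities

Test (1.1) with $u$, using $\operatorname{div}(\rho\nabla^2\log\rho)=2\rho\nabla(\Delta\psi/\psi)$, and test (2.2) with $v$. This gives the classical identities

$$
\mathcal E'+2\int\rho|\mathbb Du|^2=0,\qquad
\frac d{dt}\int\Big(\tfrac12\rho|v|^2+\Pi\Big)+\int\big(\rho|\nabla v|^2+4P'(\rho)|\nabla\psi|^2\big)=0 .
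$$

For $\rho\ge\frac12$, (P) gives $K\Pi\ge\rho\log\rho-\rho+1\ge(\psi-1)^2$. For $\rho\le\frac12$ we have $\Pi\ge\Pi(\frac12)$. Thus $\Pi\ge c(\psi-1)^2$ everywhere.

Let $\sigma=\log\rho$. Then $\nabla^2\sigma=\mathbb Dv-\mathbb Du$. Integrating $\operatorname{div}(\rho|\nabla\sigma|^2\nabla\sigma)$ and using Cauchy–Schwarz gives $\int\rho|\nabla\sigma|^4\le C\int\rho|\nabla^2\sigma|^2$. Since $\nabla^2\psi=\frac12\psi\nabla^2\sigma+\frac14\psi\nabla\sigma\otimes\nabla\sigma$, we obtain Jüngel's inequality $\|\nabla^2\psi\|_2^2\le C\int\rho|\nabla^2\sigma|^2$.

Define

$$D(t)=\int\big(\rho|\nabla v|^2+\rho|\nabla^2\sigma|^2+|\nabla^2\psi|^2+P'(\rho)|\nabla\psi|^2\big),\qquad a(t)=1+D(t).$$

We have shown that

$$
\sup_t\Big(\int\rho(|u|^2+|v|^2)+\|\psi-1\|_{H^1}^2\Big)+\int D\,dt\le C,\tag{3.2}
$$

with a constant independent of the length of the time interval. In particular,

$$|\{\rho<\tfrac34\}|+\int_{\{\rho>2\}}\rho\le C,\qquad \int_0^Ta\,dt\le C.\tag{3.3}$$

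Put $R(t)=\|\rho(t)\|_\infty\ge1$. The embedding $H^2\subset C^{1/2}$ gives

$$R\le Ca,\qquad |\psi(x,t)-\psi(y,t)|\le C\,a(t)^{1/2}|x-y|^{1/2}.\tag{3.4}$$

**Lemma 3.2.** *If $d=2$, then $h(R)\le Ca$. If $d=3$, then $R\,h(R)^{1/2}\le Ca$.*

*Proof.* For $d=2$, interpolation gives $\|\psi-1\|_\infty^2\le C\|\psi-1\|_{H^{1+1/\gamma}}^2\le Ca^{1/\gamma}$. Hence $h(R)\le CR^\gamma\le Ca$.

For $d=3$ we may assume $R\ge16$. The function $f=(\psi-\frac12\sqrt R)_+$ has compact support, and $P'(\rho)\ge c\,h(R)$ there. The Gagliardo–Nirenberg and Sobolev inequalities give

$$\tfrac14R=\|f\|_\infty^2\le C\|f\|_6\|\nabla f\|_6\le C\|\nabla f\|_2\|\nabla^2\psi\|_2\le C\,h(R)^{-1/2}D .\qquad∎$$

The next lemma removes the dependence on initial values.

**Lemma 3.3.** *Let $b>0$, and let $z\ge1$ be a $C^1$ function on $[t_0,T]\subset[0,T]$ with*
$$z'\le Caz-c\,a^{-b}z^{5/4}.$$
*Then $z\le C'$ on $[t_0+\tau,T]$, where $C'$ does not depend on $z(t_0)$.*

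*Proof.* The function $y=z^{-1/4}$ satisfies $y'\ge-\frac C4ay+\frac c4a^{-b}$. By (3.3), Gronwall's inequality and Jensen's inequality,

$$y(t)\ge c'\int_{t-\tau}^ta^{-b}\ge c'\tau^{1+b}\Big(\int_0^Ta\Big)^{-b}.\qquad∎$$

### 3.2 A vector field adapted to the low-density region

By (3.4), there is $\delta(t)=c/a(t)\le1$ such that

$$|x-y|\le\delta(t)\quad\Longrightarrow\quad|\psi(x,t)-\psi(y,t)|\le\tfrac1{10}.\tag{3.5}$$

**Lemma 3.4.** *There is a smooth vector field $A(x,t)$ with symmetric gradient such that*
$$|A|\le\tfrac14,\qquad 0\le\nabla A\le\tfrac14I,\qquad |A_t|+|\Delta A|\le C_A,$$
$$\nabla A\ge c\,a^{-3}I\quad\text{on }\{\rho\le\tfrac12\}.$$
*The constant $C_A$ has the same dependence as $C$.*

*Proof.* Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac23]$ and to $0$ on $[\frac34,\infty)$. By (3.3) there is a constant $\epsilon>0$ with $\epsilon\int\chi(\rho)\le\frac14$ at all times. With $\langle z\rangle=(1+|z|^2)^{1/2}$, put

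$$A(x,t)=\epsilon\int\frac{x-y}{\langle x-y\rangle}\,\chi(\rho(y,t))\,dy .$$

The kernel is $\nabla\langle z\rangle$. It has modulus at most one, its derivatives are bounded, and $\langle z\rangle^{-3}I\le\nabla^2\langle z\rangle\le I$. This gives the global bounds on $A$, $\nabla A$ and $\Delta A$.

The continuity equation gives

$$\partial_t\chi(\rho)=-\operatorname{div}\big(\chi'(\rho)\rho u\big)+2\rho\chi''(\rho)\,(\psi u)\cdot\nabla\psi .$$

By (3.2) and (3.3), both $\chi'(\rho)\rho u$ and the last term are bounded in $L^1$. Moving the divergence onto the kernel bounds $A_t$.

Finally, if $\rho(x,t)\le\frac12$, then (3.5) gives $\rho\le\frac23$ on $B(x,\delta)$. Hence $\nabla A(x,t)\ge c\,\delta^dI\ge c\,a^{-3}I$. ∎

### 3.3 The moment inequality

Fix $\lambda\ge1$. In this subsection, constants may also depend on $\lambda$. For $\xi\in\mathbb R^d$ define

$$N(t,x,\xi)=\big(\lambda+C_A(T-t)\big)|\xi|-A(x,t)\cdot\xi .$$

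This function is convex in $\xi$, and Lemma 3.4 gives

$$N_t+\Delta_xN\le0,\qquad(\lambda-\tfrac14)|\xi|\le N\le C|\xi|.\tag{3.6}$$

Set

$$n(x,t)=N(t,x,v(x,t)),\qquad Q=v\cdot(\nabla A)v\ge0 .$$

By Lemma 3.4, (3.2) and Chebyshev's inequality,

$$|(\nabla A)v|^2\le\tfrac14Q,\qquad \int_{\{n>\ell\}}\rho\le C_1\ell^{-2}\quad(\ell>0).\tag{3.7}$$

We use two pairs $(\phi,\alpha)$:

$$\phi_1(s)=(s-1)_+^4,\quad\alpha_1=1;\qquad\qquad\phi_2(s)=\sum_{j\ge4}\frac{(s-1)_+^j}{j!},\quad\alpha_2=\tfrac43 .$$

Both functions are convex and $C^2$, vanish for $s\le1$, and map $[1,\infty)$ bijectively onto $[0,\infty)$. For an absolute constant $s_0$, both satisfy

$$\phi'\le s\phi'',\qquad(\phi')^2\le C\phi\phi'',\qquad \phi'-\tfrac12\phi''\ge\tfrac14s^{\alpha-2}\phi\ \ \text{for }s\ge s_0.\tag{3.8}$$

The first inequality holds because $\phi''$ is nondecreasing. The other two follow from the behaviour as $s\downarrow1$ and $s\to\infty$.

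**Lemma 3.5.** *For either pair, let $Z(t)=\int\rho\,\phi(n)\,dx$, and define $\ell(t)\ge1$ by $\phi(\ell)=Z/(4C_1)$. Then*
$$Z'+c\,a^{-3}\ell^\alpha Z\le C(1+Z)+C\int\rho\,h(\rho)^2\phi''(n).$$

*Proof.* **Step 1: an identity.** Let $\Phi(t,x,\xi)=\phi(N)$. Its partial derivatives are evaluated at $\xi=v(x,t)$, and repeated indices are summed. Since $\Phi$ vanishes near $\xi=0$ and $v\to0$ at infinity, all integrands below have compact support. By the continuity equation and (2.2),

$$Z'=\int\rho(\Phi_t+u_k\Phi_{x_k})+\int\Phi_{\xi_i}\big(\partial_k(\rho\,\partial_kv_i)-\partial_iP\big).$$

Use $\rho u=\rho v-\nabla\rho$ and integrate by parts:

$$
\begin{aligned}
\int\rho u_k\Phi_{x_k}&=\int\rho\big(v_k\Phi_{x_k}+\Delta_x\Phi+\Phi_{x_k\xi_i}\partial_kv_i\big),\\
\int\Phi_{\xi_i}\partial_k(\rho\,\partial_kv_i)&=-\int\rho\big(\Gamma+\Phi_{x_k\xi_i}\partial_kv_i\big),\qquad\Gamma:=\Phi_{\xi_i\xi_j}\partial_kv_i\,\partial_kv_j .
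\end{aligned}
$$

The mixed terms cancel. With $\theta=P/\rho$, we obtain

$$Z'+\int\rho\,\Gamma=\int\rho\Big(\Phi_t+v\cdot\nabla_x\Phi+\Delta_x\Phi+\theta\,\Phi_{\xi_i\xi_j}\partial_iv_j+\theta\,\Phi_{x_i\xi_i}\Big).\tag{3.9}$$

**Step 2: pointwise bounds.** By (3.6),

$$\Phi_t+v\cdot\nabla_x\Phi+\Delta_x\Phi\le-\phi'Q+\phi''|(\nabla A)v|^2 .$$

The matrix $\Phi_{\xi\xi}=\phi''N_\xi\otimes N_\xi+\phi'N_{\xi\xi}$ is nonnegative. Its trace is at most $C(\phi''+\phi'/n)\le C\phi''$. Cauchy–Schwarz for this matrix gives

$$\theta\,\Phi_{\xi_i\xi_j}\partial_iv_j\le\tfrac12\Gamma+C\theta^2\phi''.$$

Since $\operatorname{div}A\ge0$ and $\theta\ge0$,

$$\theta\,\Phi_{x_i\xi_i}=-\theta\phi''N_\xi\cdot(\nabla A)v-\theta\phi'\operatorname{div}A\le\tfrac12\phi''|(\nabla A)v|^2+C\theta^2\phi''.$$

Finally, $\partial_kn=N_\xi\cdot\partial_kv-((\nabla A)v)_k$, so

$$\tfrac12\Gamma\ge\tfrac14\phi''|\nabla n|^2-\tfrac12\phi''|(\nabla A)v|^2 .$$

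Insert these four bounds in (3.9), and use (3.1) and (3.7):

$$Z'+\int\rho\Big(\tfrac14\phi''|\nabla n|^2+\big(\phi'-\tfrac12\phi''\big)Q\Big)\le C\int\rho\,h^2\phi''.$$

On $\{1<n\le s_0\}$ the quantities $Q,\phi,\phi',\phi''$ are bounded, and this set has mass at most $C_1$. Therefore (3.8) yields

$$Z'+cJ\le C+C\int\rho\,h^2\phi'',\qquad J:=\int\rho\Big(\big|\nabla\sqrt{\phi(n)}\big|^2+n^{\alpha-2}Q\,\phi(n)\Big).\tag{3.10}$$

**Step 3: coercivity.** It remains to show that

$$J+Z\ge c\,a^{-3}\ell^\alpha Z.\tag{3.11}$$

Fix $t$, and let $f=\big(\sqrt{\phi(n)}-\sqrt{\phi(\ell)}\big)_+$. Then $\phi(n)\le2f^2+2\phi(\ell)\mathbf 1_{\{n>1\}}$. By (3.7) and the choice of $\ell$,

$$\int\rho f^2\ge Z/4 .$$

Partition $\mathbb R^d$ into cubes $q$ of diameter $\delta$. There are two cases.

*Case 1: $\rho\le\frac12$ throughout $q$.* Where $f\ne0$ we have $n>\ell$, and Lemma 3.4 gives $n^{\alpha-2}Q\ge c\,a^{-3}\ell^\alpha$. Thus

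$$c\,a^{-3}\ell^\alpha\int_q\rho f^2\le\int_q\rho\,n^{\alpha-2}Qf^2 .$$

*Case 2: $\rho>\frac12$ somewhere in $q$.* By (3.5), $\inf_q\rho\ge\frac13$ and $\sup_q\rho\le2\inf_q\rho$. Hence $|q\cap\{n>\ell\}|\le C\ell^{-2}$ by (3.7). Hölder's inequality and the scaled Sobolev inequality on $q$ give

$$\int_qf^2\le C\ell^{-4/3}\|f\|_{L^6(q)}^2\le C\ell^{-4/3}\int_q\big(|\nabla f|^2+\delta^{-2}f^2\big).$$

The weight $\rho$ is comparable to a constant on $q$. Since $\alpha\le\frac43$ and $\delta^{-2}\le Ca^3$, it follows that

$$c\,a^{-3}\ell^\alpha\int_q\rho f^2\le\int_q\rho\big(|\nabla f|^2+f^2\big).$$

Sum over all cubes, using $f^2\le\phi(n)$ and $|\nabla f|\le|\nabla\sqrt{\phi(n)}|$. This proves (3.11), and the lemma follows from (3.10). ∎

### 3.4 The fourth moment and the upper density bound

Take $\lambda=1$ and $\phi=\phi_1$, so that $\ell\ge cZ^{1/4}$. Define

$$G(\rho)=0\quad(\rho\le2),\qquad G(\rho)=\int_2^\rho(\rho-s)\frac{h(s)^2}s\,ds\quad(\rho>2).$$

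Then $G(\rho)\le C\rho^{2\gamma+2}$, and $G(\rho)\ge c\rho\,h(\rho)^2$ for $\rho\ge4$. The first equation of (2.1) gives

$$\frac d{dt}\int G(\rho)=\int G''(\rho)\big(\rho v\cdot\nabla\rho-|\nabla\rho|^2\big)\le\tfrac14\int_{\{\rho>2\}}\rho\,h^2|v|^2 .\tag{3.12}$$

Put $Y=e+Z+\int G(\rho)$ and $S=\{n>1\}\cup\{\rho>2\}$. By (3.3) and (3.7), $\int_S\rho\le C$. Consequently $\int_S\rho(n^4+h^2)\le CY$, and

$$\int_S\rho\,h^2n^2\le h(R)\int_S\rho\,(h^2+n^4)\le Ch(R)Y .$$

Adding (3.12) to Lemma 3.5 therefore gives $Y'+c\,a^{-3}Z^{5/4}\le Ch(R)Y$.

By (3.3) and (3.4), $e+\int G\le Ca^{2\gamma+2}$. With $b=\frac54(2\gamma+2)\ge5$, this says that $a^{-b}(e+\int G)^{5/4}\le C$. Hence

$$Y'+c\,a^{-b}Y^{5/4}\le Ch(R)\,Y.\tag{3.13}$$

We claim that

$$h(R)\le Ca\log Y.\tag{3.14}$$

For $d=2$ this follows from Lemma 3.2. Let $d=3$; we may assume $R\ge16$. Because $\gamma\le3$ and $\beta\le2$, we have $h(R)^{1/2}\le CR\log R$. Lemma 3.2 then gives $h(R)\le Ca\log R$, which proves (3.14) if $R\le Y$.

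Suppose instead that $R>Y$. By (3.4), $\rho\ge R/4$ on a ball of radius $cR/a$ centred at a maximum point of $\rho$. Thus

$$R>Y\ge c\,(R/a)^3\,R\,h(R)^2,$$

so $R^3h(R)^2\le Ca^3$. Since $h(R)\le CR^3$, we get $h(R)\le Ca$. This proves (3.14).

By (3.13) and (3.14), the function $z=\log Y$ satisfies

$$z'\le Caz-c\,a^{-b}e^{z/4}\le Caz-c'a^{-b}z^{5/4}.$$

Lemma 3.3 bounds $Y$ on $[\tau,T]$. Since $|v|^4\le C(|v|^2+\phi_1(n))$,

$$\int\rho|v|^4\le C\qquad\text{on }[\tau,T].\tag{3.15}$$

In particular, $\|m\|_4\le CR^{3/4}$ on this interval. By (3.3) and (3.4), there is $t_1\in[\tau,2\tau]$ with $R(t_1)\le C$. Duhamel's formula for $\rho$ gives

$$R(t)\le R(t_1)+C\int_{t_1}^t(t-s)^{-\frac12-\frac d8}R(s)^{3/4}\,ds .$$

As $\frac12+\frac d8<1$, the finite number $R^*=\sup_{[t_1,T]}R$ satisfies $R^*\le C+C(R^*)^{3/4}$. Therefore

$$\rho\le C\qquad\text{on }[2\tau,T].\tag{3.16}$$

### 3.5 Exponential moments

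Let $\mu\ge1$ be arbitrary. Take $\lambda=\mu+1$ and $\phi=\phi_2$. Since $\ell\ge1$ and $\phi_2(\ell)\le e^\ell$, we have $\ell\ge c_\mu\log(e+Z)$. Also $\phi_2''\le C(\phi_2+\mathbf 1_{\{s>1\}})$. By Lemma 3.5, (3.7) and (3.16),

$$Z'+c_\mu a^{-3}Z\log^{4/3}(e+Z)\le C_\mu(1+Z)\qquad\text{on }[2\tau,T].$$

Thus $z=\log(e+Z)$ satisfies $z'\le C_\mu-c_\mu a^{-3}z^{4/3}$. Lemma 3.3 gives $Z\le C_\mu$ on $[3\tau,T]$.

Now $e^{\mu|v|}\le e^n\le C(1+\phi_2(n))$ and $|v|^8\le C(|v|^2+\phi_2(n))$. Together with (3.2) and (3.3), these inequalities give

$$\int_{\{\rho<1/e\}}\rho\,e^{\mu|v|}\le C_\mu,\qquad\int\rho|v|^8\le C\qquad\text{on }[3\tau,T].\tag{3.17}$$

The next step uses the freedom to take $\mu$ large.

### 3.6 The lower density bound

By (2.1), the function $w=-\log\rho$ solves

$$w_t-\Delta w+|\nabla w|^2=\operatorname{div}v-v\cdot\nabla w.\tag{3.18}$$

Let $W=(w-1)_+$ and $\Omega(t)=\{W>0\}=\{\rho<1/e\}$. By (3.3), $|\Omega|\le C$.

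On $\Omega$ put $g=(\mu|v|-w)_+$. Then $e^g\le1+\rho e^{\mu|v|}$. Hence, for $t\in[3\tau,T]$, (3.17) gives

$$\mu|v|\le W+1+g\ \text{ on }\Omega,\qquad\int_\Omega(1+g)^5\le C_\mu.\tag{3.19}$$

Multiply (3.18) by $4W^3$ and integrate:

$$\frac d{dt}\int W^4+\int(12W^2+4W^3)|\nabla W|^2=-\int(12W^2+4W^3)\,v\cdot\nabla W .$$

Young's inequality and (3.19) yield

$$
\begin{aligned}
\frac d{dt}\int W^4+2\int W^3|\nabla W|^2&\le\int(6W^2+2W^3)|v|^2\\
&\le\frac8{\mu^2}\int_\Omega(W+1+g)^5\le\frac{128}{\mu^2}\int W^5+C_\mu .
\end{aligned}
$$

Apply the Poincaré inequality $\|f\|_2^2\le C|\{f\ne0\}|^{2/d}\|\nabla f\|_2^2$ to $f=W^{5/2}$. It gives

$$2\int W^3|\nabla W|^2\ge c_0\int W^5,$$

where $c_0$ does not depend on $\mu$. Fix $\mu\ge1$ with $\mu^2\ge256/c_0$. By Hölder's inequality on $\Omega$, the function $z=1+\int W^4$ then satisfies $z'\le C-cz^{5/4}$.

Lemma 3.3 bounds $z$ on $[4\tau,T]$. Using (3.19) on $\Omega$ and (3.15) outside $\Omega$, we obtain the unweighted estimate

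$$\|W\|_4+\|v\|_4\le C\qquad\text{on }[4\tau,T].$$

Equation (3.18) implies $w_t-\Delta w\le\operatorname{div}v+\frac14|v|^2$. The heat kernel is positive and $w\le1+W$. So, for $t\in[5\tau,T]$,

$$w(x,t)\le1+C\tau^{-d/8}\|W(t-\tau)\|_4+C\int_0^\tau\Big(s^{-\frac12-\frac d8}\|v(t-s)\|_4+s^{-\frac d4}\|v(t-s)\|_4^2\Big)ds\le C .$$

Thus $\rho\ge c$ on $[5\tau,T]$.

Finally, (3.1), (3.2), (3.16) and (3.17) bound $\|m\|_2$, $\|\rho\,v\otimes v\|_4$ and $\|P(\rho)\|_\infty$ on $[5\tau,T]$. Duhamel's formula for $m$ gives

$$\|m(T)\|_\infty\le C\tau^{-d/4}+C\int_0^\tau\big(s^{-\frac12-\frac d8}+s^{-\frac12}\big)ds\le C .$$

This completes the proof of Proposition 3.1. ∎

## 4. Proof of Theorem 1

**Data in $\mathcal B_M$.** Lemma 2.1 gives a unique maximal strong solution on an interval $[0,T^*)$. It is regular for $t>0$, and its energy is nonincreasing.

Let $0<\tau\le1$. Proposition 3.1, applied on $[t-6\tau,t]$, bounds $\rho$, $1/\rho$ and $m$ pointwise for $6\tau<t<T^*$. Then (3.2) bounds $\|U\|_2$ at those times, and Lemma 2.2 bounds every $H^k$ norm of $U$ for $7\tau<t<T^*$. These bounds depend only on $d,P,E,\tau,k$.

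Choose $7\tau<T_M$. Together with Lemma 2.1 on $[0,T_M]$, the bounds show that the solution stays in a fixed $\mathcal B_{M'}$. Lemma 2.1 then forces $T^*=\infty$, which proves (d). Since $\tau$ is arbitrary and $u=(m-\nabla\rho)/\rho$, part (a) also holds for these data.

**Finite-energy data.** Let $\psi_0=\sqrt{\rho_0}$, and truncate $\psi_0$ to the range $[1/j,j]$. The truncation errors tend to zero in $H^1$, and the integrals of $\Pi$ converge by monotone convergence. Mollifying each truncation at a small enough scale gives smooth functions $\psi_0^j\in[1/j,j]$ with

$$\|\psi_0^j-\psi_0\|_{H^1}\to0,\qquad\int\Pi\big((\psi_0^j)^2\big)\to\int\Pi(\rho_0).$$

Choose $u_0^j\in C_c^\infty$ with $\psi_0^ju_0^j\to\psi_0u_0$ in $L^2$. The data $((\psi_0^j)^2,u_0^j)$ satisfy (1.2), and their energies tend to $\mathcal E_0$.

The corresponding global solutions satisfy (a) uniformly in $j$, and the equations bound their time derivatives. A subsequence therefore converges in $C^\infty_{\rm loc}(\mathbb R^d\times(0,\infty))$ to a solution satisfying (a). This solution is regular for $t>0$, and Fatou's lemma gives $\mathcal E(t)\le\mathcal E_0$.

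**Proof of (b).** By (P), $\Pi(\rho)\ge c\rho h(\rho)$ for $\rho\ge2$, so $P\le C(1+\Pi)$. The energy bound and (3.2) therefore give the following bounds for the approximate solutions, uniformly in $j$:

- $\rho u$, $\rho u\otimes u$ and $P$ are bounded in $L^\infty_tL^1_{\rm loc}$;
- $\rho\,\mathbb Du$ and $\rho\nabla^2\log\rho$ are bounded in $L^2_tL^1_{\rm loc}$.

Hence, when tested against a fixed $\varphi\in C_c^\infty$, the density and momentum at time $t$ differ from their initial values by at most $C_\varphi(t+\sqrt t)$. This estimate passes to the limit. Thus $(\rho,\rho u)(t)\to(\rho_0,\rho_0u_0)$ in distributions as $t\downarrow0$.

Let $t_i\downarrow0$. By (3.2) and Rellich's theorem, along a subsequence $\psi(t_i)-1$ converges weakly in $H^1$, strongly in $L^2_{\rm loc}$, and almost everywhere. The limit must be $\psi_0-1$. We may also assume $(\psi u)(t_i)\rightharpoonup\Lambda$ in $L^2$. Then $\psi_0\Lambda=\rho_0u_0$, so $\Lambda=\psi_0u_0$ on $\{\rho_0>0\}$. Lower semicontinuity gives

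$$\mathcal E_0+\tfrac12\int_{\{\rho_0=0\}}|\Lambda|^2\le\liminf\mathcal E(t_i)\le\limsup\mathcal E(t_i)\le\mathcal E_0 .$$

It follows that $\Lambda=\psi_0u_0$ almost everywhere, and that each of the three parts of the energy converges. Hence $\psi u$ and $\nabla\psi$ converge strongly in $L^2$. Since $(\psi-1)^2\le C\Pi(\rho)$, the generalized dominated convergence theorem gives strong $L^2$ convergence of $\psi-1$ as well.

The sequence $t_i$ was arbitrary, so the convergence holds as $t\downarrow0$. Letting $s\downarrow0$ in the energy identity on $[s,t]$ gives the energy equality.

**Proof of (c).** Let $y(t)=\|\nabla\rho\|_2^2+\|\nabla u\|_2^2$. By (a), the positivity of $P'$ and the identity $\nabla u=\nabla v-\nabla^2\log\rho$, we have $y\le CD$ for $t\ge1$. So $y$ is integrable on $[1,\infty)$ by (3.2).

Part (a) and the equations also bound $y'$ on $[1,\infty)$. Hence $y(t)\to0$. The Gagliardo–Nirenberg inequality and the uniform Sobolev bounds in (a) now give (c). ∎

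## 5. Proof of Theorem 2

**(i)** Let $|\kappa-1|\le\frac12$. Define $\mathcal E_\kappa$ like $\mathcal E$, but with capillary term $2\kappa|\nabla\sqrt\rho|^2$. This energy is nonincreasing along strong solutions of the $\kappa$-system, and $\frac12\mathcal E\le\mathcal E_\kappa\le\frac32\mathcal E$. So every strong solution starting in $\mathcal B_M$ satisfies

$$\mathcal E(t)\le E:=3\sup_{\mathcal B_M}\mathcal E\tag{5.1}$$

for as long as it exists.

By Theorem 1(a), there is $M_1\ge M$ such that the time-one map for $\kappa=1$ sends every datum of class (1.2) with $\mathcal E\le E$ into $\mathcal B_{M_1}$. By Theorem 1(d), all trajectories for $\kappa=1$ starting in $\mathcal B_{2M_1}$ stay in some $\mathcal B_{M_2}$.

Apply Lemma 2.1, with $2M_2$ in place of $M$, on finitely many consecutive intervals covering $[0,1]$. This gives $\eta\in(0,\min\{\frac12,\eta_{2M_2}\}]$ with the following property. If $|\kappa-1|\le\eta$, the $\kappa$-solution from any datum in $\mathcal B_{2M_1}$ exists on $[0,1]$ and stays in $\mathcal B_{2M_2}$. Moreover, its state $U$ stays within $C|\kappa-1|$ in $H^3\times H^2$ of the solution for $\kappa=1$ with the same datum.

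Suppose that the datum also has $\mathcal E\le E$. Then the solution for $\kappa=1$ lies in $\mathcal B_{M_1}$ at time one. After decreasing $\eta$, the $\kappa$-solution therefore lies in $\mathcal B_{2M_1}$ at time one.

For data in $\mathcal B_M$, (5.1) allows this step to be repeated indefinitely with the same $\eta$. The solution is global and stays in $\mathcal B_{2M_2}$. Uniqueness follows from Lemma 2.1.

**(ii)** Let $3<\gamma\le4$. By Lemma 2.1, solutions starting in $\mathcal B_M$ exist on $[0,T_M]$ and satisfy $\rho\le R_1$ there, with $T_M$ and $R_1$ independent of $\gamma$. Their initial energies have a bound $E$ that is also independent of $\gamma$.

Let $R_0$ be the larger of $R_1$ and the constant in Proposition 3.1 for

$$h(\rho)=(e+\rho)^2,\qquad K=30,\qquad \tau=T_M/7,$$

and this $E$. Choose $\gamma_M\in(3,4]$ with $(2R_0)^{\gamma_M-3}\le2$. Let $\zeta$ be smooth and nondecreasing, with $\zeta(s)=s$ for $s\le R_0$ and $\zeta\le2R_0$. For $3<\gamma\le\gamma_M$ define

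$$\widetilde P(\rho)=\int_0^\rho\gamma s^2\zeta(s)^{\gamma-3}\,ds .$$

Then $\widetilde P=\rho^\gamma$ on $[0,R_0]$. Also $\widetilde P'\le8\rho^2$ everywhere, and $\widetilde P'\ge\frac32\rho^2$ for $\rho\ge\frac12$. So $\widetilde P$ satisfies (P) with $h=(e+\rho)^2$ and $K=30$.

Theorem 1(d) gives a global strong solution for the pressure $\widetilde P$, which stays in some $\mathcal B_{M'}$. On $[0,T_M]$ it coincides with the local solution above, by uniqueness. For $t\ge T_M$, Proposition 3.1 gives $\rho\le R_0$. Hence $\widetilde P(\rho)=\rho^\gamma$ along the whole solution, and it solves the original system. Uniqueness again follows from Lemma 2.1. ∎

## References

1. P. Antonelli, L. E. Hientzsch, S. Spirito, *Global existence of finite energy weak solutions to the quantum Navier–Stokes equations with non-trivial far-field behavior*, J. Differential Equations 290 (2021).
2. P. Antonelli, S. Spirito, *Global existence of finite energy weak solutions of quantum Navier–Stokes equations*, Arch. Ration. Mech. Anal. 225 (2017).
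3. D. Bresch, B. Desjardins, C.-K. Lin, *On some compressible fluid models: Korteweg, lubrication, and shallow water systems*, Comm. Partial Differential Equations 28 (2003).
4. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).
5. Y. Gu, X. Huang, M. Lei, *Large data global strong solutions to the quantum Navier–Stokes equations with degenerate viscosity*, arXiv:2610.36480.
6. Y. Gu, X. Huang, W. Meng, H. Zhou, *Global-in-time strong solutions for the 2D and 3D generalized compressible Navier–Stokes–Korteweg system with arbitrarily large initial data*, arXiv:2603.11762.
7. X. Huang, Y. Gu, M. Lei, *Global strong solutions with large initial data for the Cauchy problem of the multi-dimensional compressible Navier–Stokes–Korteweg system*, arXiv:2602.10700.
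8. X. Huang, M. Lei, H. Zhou, *On the Cauchy problem for the multi-dimensional compressible Navier–Stokes–Korteweg system: global strong solutions with arbitrarily large initial data*, arXiv:2604.23652.
9. X. Huang, W. Meng, *On the large-time behavior of strong solutions to the generalized compressible Navier–Stokes–Korteweg system in 2D and 3D for arbitrarily large initial data*, arXiv:2608.10546.
10. X. Huang, W. Meng, X. Zhang, *Global regularity of the multi-dimensional compressible Navier–Stokes–Korteweg system with large initial data*, arXiv:2602.00455.
11. X. Huang, H. Zhou, *Global strong solutions of the three-dimensional quantum Navier–Stokes–Poisson system with large initial data*, arXiv:2611.36980.
12. X. Huang, H. Zhou, *Global strong solutions to the three-dimensional quantum Navier–Stokes–Poisson system with far-field vacuum*, arXiv:2611.37008.
13. A. Jüngel, *Global weak solutions to compressible Navier–Stokes equations for quantum fluids*, SIAM J. Math. Anal. 42 (2010).
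14. I. Lacroix-Violet, A. Vasseur, *Global weak solutions to the compressible quantum Navier–Stokes equation and its semi-classical limit*, J. Math. Pures Appl. 114 (2018).
15. J. Li, B. Lü, H. Zhou, *Global strong solution to multi-dimensional compressible quantum Navier–Stokes equation in bounded domains with large initial data*, arXiv:2610.34394.
16. P.-L. Lions, B. Perthame, *Lemmes de moments, de moyenne et de dispersion*, C. R. Acad. Sci. Paris Sér. I Math. 314 (1992).
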